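\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,microtype}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\UP}{\mathsf{UP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Pt}{\mathsf{P}}
\newcommand{\Ppoly}{\mathsf{P/poly}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}
\title{Unique Decoding with Preprocessing:\\ As Hard as Inverting Any Injective Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A decoder with preprocessing is a polynomial-time algorithm that may consult polynomially many bits of advice. The advice can depend arbitrarily on the code or lattice, but not on the received word.

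We characterize the complexity of such decoders inside the unique decoding radius. Each of the following tasks is feasible if and only if every injective Boolean circuit has an inverse of polynomial size:
\begin{itemize}
\item Bounded distance decoding of $N$-dimensional lattices at radius $N^{-1/2+\varepsilon}\lambda_1$, for any fixed $\varepsilon\in(0,\frac12)$. The exponent $-\frac12$ is optimal, since radius $O(\sqrt{\log N/N})\,\lambda_1$ is known to be feasible.
\item Correcting $N^{\varepsilon}$ errors in binary linear codes of length $N$ that meet the Gilbert--Varshamov bound, at any fixed relative distance.
\end{itemize}
Both tasks are therefore infeasible unless $\UP\subseteq\Ppoly$. We also show that all explicit asymptotically good linear codes can be decoded from $N^\varepsilon$ errors in polynomial time if and only if $\Pt=\UP$. The proofs rest on a local-to-global theorem for sparse signed measures on $\F_2^n$, built from linear lossless condensers.
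\end{abstract}

\section{Introduction}

A code is designed once and then used many times, on words that have fewer errors than half its minimum distance. A hardness result that reflects this setting must allow unlimited time to study the code, and must also stay inside the unique decoding radius. For lattices, the corresponding problem is $\alpha$-bounded distance decoding ($\alpha$-BDD) with preprocessing, where the target is within $\alpha\lambda_1$ of the lattice and $\alpha<\frac12$. Liu, Lyubashevsky and Micciancio \cite{LLM06} solved it for $\alpha=O(\sqrt{\log N/N})$, and Dadush, Regev and Stephens-Davidowitz \cite{DRS14} posed its complexity as an open problem. We prove that for both codes and lattices, a very small radius already captures the full difficulty of unique decoding:\footnote{Formal definitions are in Section \ref{secdefs}.}

\begin{theorem}\label{mainthm}
Fix any constants $\varepsilon,\delta,\alpha\in(0,\frac12)$. The following statements are equivalent.
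\begin{enumerate}
\item Every injective Boolean circuit of size $n$ has a left inverse of size $n^{O(1)}$.
\item Binary linear codes can be decoded with preprocessing from any number of errors below half their minimum distance.
\item Binary linear codes of length $N$, relative distance at least $\delta$ and rate at least $1-h(\delta)$ can be decoded with preprocessing from $N^{\varepsilon}$ errors.
\item $\alpha$-BDD can be solved with preprocessing.
\item $N^{-1/2+\varepsilon}$-BDD in dimension $N$ can be solved with preprocessing.
\end{enumerate}
Each of them implies $\UP\subseteq\Ppoly$, and in particular that integers can be factored by circuits of polynomial size.
\end{theorem}

Our reductions are deterministic, which gives a uniform version as well.

\begin{theorem}\label{uniformthm}
Fix any constants $\varepsilon,R\in(0,1)$. The following statements are equivalent.
\begin{enumerate}
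\item $\Pt=\UP$.
\item Every explicit family of binary linear codes $C_N$ can be decoded in polynomial time from $e(N)$ errors, for every function $e(N)<\frac12d_{\min}(C_N)$ computable in time $N^{O(1)}$.
\item Every explicit asymptotically good family of binary linear codes of rate at least $R$ can be decoded in polynomial time from $N^{\varepsilon}$ errors.
\end{enumerate}
\end{theorem}

Both results follow from the next theorem. It realizes an arbitrary injective function as the syndrome map of a code, applied to errors that are far lighter than the minimum distance.

\begin{theorem}\label{syndromethm}
For every $\gamma\in(0,1)$ there are an integer $c$ and a deterministic algorithm as follows. Given a circuit $f$ of size $n\geq2$ and an integer $N\geq n^c$, the algorithm runs in time $N^{O(1)}$ and outputs a $\{0,\pm1\}$-matrix $H$ with $N$ columns, along with circuits for maps $z\mapsto e_z\in\{0,1\}^N$, $e_z\mapsto z$ and $y\mapsto \sigma_y$, such that:
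\begin{enumerate}
\item For every input $z$ of $f$, the vector $e_z$ has weight at most $N^\gamma$ and $He_z=\sigma_{f(z)}$ over $\Z$.
\item If $f$ is injective, then any set of at most $N^{1-\gamma}$ columns of $H$ is linearly independent modulo every prime.
\end{enumerate}
\end{theorem}

Theorem \ref{uniformthm} cannot be strengthened to many-one $\NP$-hardness unless $\NP=\UP$, because the words within distance $e(N)$ of an explicit code form a language in $\UP$. All of our results concern worst-case errors, and we do not settle the range between $\log N$ and $N^{o(1)}$ errors.

\subsection{Previous Work}

Berlekamp, McEliece and van Tilborg \cite{BMT78} proved that finding a nearest codeword is $\NP$-hard. Bruck and Naor \cite{BN90} showed that this remains true with preprocessing, and Micciancio \cite{Mic01} did the same for lattices. Hardness of approximation with preprocessing was then studied in \cite{FM04,Reg04,KPV12}, among other works. These results do not place the target inside the unique decoding radius.

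A second line of work bounds the number of errors in terms of the minimum distance. Dumer, Micciancio and Sudan \cite{DMS03} proved hardness at every fraction of the distance above $\frac12$, and Regev \cite{Reg04} treated the version of their problem with preprocessing. Euclidean $\alpha$-BDD was shown to be hard for $\alpha>1/\sqrt2$ in \cite{LLM06}. Bennett and Peikert \cite{BP20} obtained hardness, also with preprocessing, in $\ell_p$ norms with $\alpha\to\frac12$ as $p\to\infty$.

The closest recent work is that of Kudria and Luo \cite{KL26}, on the hardness of unique shortest vectors and of bounded distance decoding inside the unique decoding radius. See also \cite{SVP26}, on the inapproximability of the shortest vector and minimum distance problems. We use no result from these two papers and have not compared the constructions in detail. In the standard formulations of these problems, the code or lattice is part of the input, so a reduction can adapt it to the instance and isolate one solution. In our setting a single code has to serve all targets at once. To our knowledge, neither Theorem \ref{mainthm} nor Theorem \ref{uniformthm} was known.

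On the algorithmic side, information set decoding \cite{Pra62} corrects $O(\log N)$ errors in any asymptotically good linear code. Bogdanov, Chatterjee, Li and Vasudevan \cite{BCLV26} used preprocessing to gain a further logarithmic factor in the error rate for balanced codes. For lattices, we have the following benchmark.

\begin{theorem}[\cite{LLM06}; see also \cite{DRS14}]\label{llm}
In dimension $N$, $\alpha$-BDD can be solved with preprocessing for $\alpha=O(\sqrt{\log N/N})$.
\end{theorem}

By Theorem \ref{mainthm}, this radius cannot be enlarged by a factor $N^{\varepsilon}$ unless $\UP\subseteq\Ppoly$.

\subsection{Proof Techniques}

Let $x\in\F_2^n$ list the values of all wires of $f$ on input $z$. We choose a small number of linear hashes of $x$, each with almost $\log N$ output bits. The vector $e_z$ contains one table per hash, with a single $1$ at the hash value. Whenever one hash determines another, the parity checks require the second table to be a marginal of the first.

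Our goal is to show that every sparse solution of these checks is a linear combination of the table vectors of a few actual points of $\F_2^n$. Further checks then force these points to be correct computations. By injectivity they have distinct outputs, and so they cannot cancel in the tables that hash the output. This gives the lower bound on the minimum distance.

The main step is a random walk on hashes, with two kinds of moves:
\begin{itemize}
\item Append some linear forms to the current hash. This cannot shrink the support of its table.
\item Compress the hash with a lossless condenser and a fresh seed. This shrinks the support very little on average.
\end{itemize}
We design the walk so that its endpoint has a distribution independent of its starting point. Starting from the largest table, we conclude that a typical endpoint has nearly maximal support. Most points in its support then have a unique extension to each additional coordinate, and these extensions spell out points of $\F_2^n$. Subtracting those points halves the largest support, and we repeat.

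A single walk does not give short enough hashes, so we recurse. One walk writes $x$ as a matrix and hashes its rows and columns in alternation, which roughly takes the square root of the hash length. Another reads $x$ in a constant number of blocks, and removes the remaining polylogarithmic overhead.

Several ingredients come from earlier work. Indicator tables with marginal constraints appear in \cite{ABSS97}. Dinur, Kindler, Raz and Safra \cite{DKRS03} introduced signed ``super-assignments'' and decomposed those of small norm into global assignments. Our Theorem \ref{gluingthm} is a statement of this kind, which tolerates supports nearly as large as the tables themselves. The use of unique neighbors against cancellation is as in expander codes \cite{SS96}, the comparison of rows with columns is as in tests for tensor codes \cite{BS06}, and the recursion is a form of proof composition \cite{AS98}. We amplify distance as in \cite{ABNNR92}, and the link between $\UP$ and injective functions is due to \cite{Ko85,GS88}.

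\section{Notation and Preliminaries}

Logarithms are in base $2$, and $h$ is the binary entropy function. For a vector or function $v$, we write $\wt(v)$ for the size of its support. We rely on the following known results.

\begin{lemma}[{\cite[Theorem 3.3]{GUV09}}]\label{guv}
Let $Q\in\F_q[X]$ be irreducible of degree $a$, and let $g,r$ be positive integers. For $s\in\F_q$ and $F\in\F_q[X]$ of degree less than $a$, put
\[
\Phi_s(F):=\big((F^{g^i}\bmod Q)(s)\big)_{i=0}^{r-1}\in\F_q^r .
\]
Then every set $S$ of at most $g^r$ such polynomials satisfies
\[
\sum_{s\in\F_q}|\Phi_s(S)|\geq\big(q-(a-1)(g-1)r\big)|S| .
\]
\end{lemma}

When $q$ and $g$ are powers of $2$, each $\Phi_s$ is $\F_2$-linear, as observed in \cite{Che10}. In that case $Q$ can be found deterministically in time polynomial in $a$ and $\log q$ \cite{Sho90}.

\begin{lemma}[Expanders; see \cite{HLW06,Alo21}]\label{expanders}
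There is a constant $\kappa$ such that for all large $M$ and all $\lambda\in(0,1)$, one can construct in time $(M/\lambda)^{O(1)}$ a regular multigraph on $M$ vertices, of degree at most $(2/\lambda)^\kappa$, in which the neighborhood of any vertex set of density $\rho$ has density at least $\rho/(\rho+\lambda^2)$.
\end{lemma}

This is Tanner's bound, applied to a power of a constant-degree expander.

\begin{lemma}[Explicit codes \cite{Zya71}]\label{goodcodes}
For every $\delta<\frac12$ there is an explicit family of binary linear codes with relative distance at least $\delta$ and constant rate. For every $R<1$ there is one with rate at least $R$ and constant relative distance.
\end{lemma}

\subsection{Decoding with Preprocessing}\label{secdefs}

Circuits have fan-in at most two. The \emph{wires} of a circuit are its inputs and gates, its \emph{size} is the number of wires, and its outputs are distinct wires. A \emph{left inverse} of $f$ is a circuit that maps $f(z)$ to $z$ for every $z$. The class $\UP$ consists of the languages that have a polynomial-time verifier accepting at most one witness for each input.

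A family of linear codes $C_N\subseteq\F_2^N$, defined for all large $N$, is \emph{explicit} if a generator matrix of $C_N$ can be computed in time $N^{O(1)}$. It is \emph{asymptotically good} if its rate and relative distance are bounded below by positive constants. Lattices have full rank and are given by integer bases, and $\lambda_1(L)$ is the Euclidean length of a shortest nonzero vector of $L$. In $\alpha$-BDD, we are given a rational target within distance $\alpha\lambda_1(L)$ of $L$ and must find the closest lattice vector.

A decoding problem can be solved \emph{with preprocessing} if one polynomial-time algorithm solves it, in all large enough lengths or dimensions, given an advice string for each code or lattice. The length of the advice must be polynomial in the description length of the code or lattice.

\subsection{Views and Tables}

Let $V$ be a finite-dimensional vector space over $\F_2$, whose elements we call \emph{forms}. A \emph{view} is a subspace $U\subseteq V$, and its \emph{width} is its dimension. For a matrix or list $Y$ of forms, $[Y]$ denotes the span of its entries. A \emph{point} of $U$ is a linear map $p:U\to\F_2$. If $U'\subseteq U$, we say that $p$ lies \emph{above} its restriction $p|_{U'}$.

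Let $\Gamma$ be an abelian group. None of our constructions will depend on $\Gamma$. A \emph{table} on $U$ is a function $\nu$ from the points of $U$ to $\Gamma$. Its \emph{marginal} on $U'\subseteq U$ is the table
\[
\nu|_{U'}(p'):=\sum_{p\text{ above }p'}\nu(p).
\]
Taking marginals is additive and transitive, and $\wt(\nu|_{U'})\leq\wt(\nu)$.

A \emph{system} in $V$ is a set of views together with a set of \emph{links}, which are pairs $U'\subseteq U$ of these views. Its \emph{size} is the total number of views and links, and its \emph{width} is the largest width of a view. An \emph{assignment} $v$ consists of a table $v_U$ on each view, such that $v_U|_{U'}=v_{U'}$ for each link. We set
\[
\|v\|:=\max_U\wt(v_U).
\]
Any table $\nu$ on $V$ \emph{induces} the assignment $v_U=\nu|_U$.

\section{Helpful Lemmas}\label{seclemmas}

In this section and the next, $t$ is a fixed positive integer and $c_0$ is a sufficiently large constant depending only on $t$. We take integers $n\geq2$ and $m\geq c_0\log n$, and put
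\[
\ell:=\lceil(1+1/t)m\rceil .
\]
An integer $W$ is \emph{admissible} if $\ell+3\leq W\leq n+\ell+3$. By the choice of $c_0$, we may assume that $m$ and $W$ exceed any given function of $t$, and that $(\log W)/m$ is smaller than any given positive function of $t$.

Our first lemma says that hashing several lists of forms with a common seed nearly preserves the support of a table. In the products $A_sY$ below, $Y$ is padded with zero rows as needed.

\begin{lemma}\label{condense}
For each admissible $W$, one can construct in time $W^{O(t)}$ matrices $A_1,\dots,A_q\in\F_2^{\ell\times2W}$, with $q\leq W^{27t}$, that have the following property. Let $Z$ be a view, let $Y$ be a matrix of forms with at most $2W$ rows and with $k$ columns, and let $\nu$ be a table on $Z+[Y]$ with $\wt(\nu)\leq2^m$. Then for a uniformly random seed $s$,
\[
\E_s\,\wt\big(\nu|_{Z+[A_sY]}\big)\geq(1-2kW^{-6})\wt(\nu).
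\]
In particular, if $Z=0$, $k=1$ and $\nu|_{[A_sY]}=0$ for every $s$, then $\nu=0$.
\end{lemma}

\begin{proof}
Write $\theta:=W^{-6}$ and $u:=\lceil\log(2W^8)\rceil$. Apply Lemma \ref{guv} with
\[
a=2W,\qquad g=2^{2tu},\qquad q=2^{(2t+1)u},\qquad r=\Big\lceil\frac{m}{2tu}\Big\rceil .
\]
Then $q\leq W^{27t}$, $g^r\geq2^m$ and $agr\leq2W^2g\leq\theta q$. The output of $\Phi_s$ has $r\log q\leq(1+\frac1{2t})m+\log q\leq\ell$ bits. Restricting $\Phi_s$ to polynomials with binary coefficients and padding its output with zeros, we obtain matrices $A_s$ such that
\begin{equation}\label{lossless}
\E_s|A_sS|\geq(1-\theta)|S|\qquad\text{for all }S\subseteq\F_2^{2W}\text{ with }|S|\leq2^m .
\end{equation}

Now let $S:=\supp\nu$. A point of $Z+[Y]$ is determined by its restriction to $Z$ and by the $k$ binary vectors that it assigns to the columns of $Y$. Passing to $Z+[A_sY]$ keeps the restriction to $Z$ and multiplies each of these vectors by $A_s$.

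Fix one column. List the distinct vectors assigned to it by points of $S$ as $w_1,w_2,\dots$, with multiplicities $n_1\geq n_2\geq\cdots$. Call $w_i$ \emph{lost} if $A_sw_i=A_sw_j$ for some $j<i$. By (\ref{lossless}), the expected number of lost vectors among the first $i$ is at most $\theta i$. Summation by parts shows that the expected total multiplicity of the lost vectors is at most
\[
\sum_i(n_i-n_{i+1})\,\theta i=\theta|S| .
\]
Restriction to $Z+[A_sY]$ is injective on the points of $S$ that have no lost vector in any column. So the image $S'$ of $S$ satisfies $\E_s|S'|\geq(1-k\theta)|S|$. At least $2|S'|-|S|$ elements of $S'$ have exactly one preimage in $S$, and the marginal is nonzero at each of them.
\end{proof}

We next construct the walks. Let $W$ be admissible and suppose that $\dim V\leq W$. A \emph{walk} in $V$ associates to every view $G$ a random sequence of views $G=U_0,U_1,\dots,U_T$, where $T\leq5W$. The sequence is generated by drawing independent seeds along the way, and of any two consecutive views, one contains the other. We write $\cW(G)$ for the system of all views and consecutive pairs that occur with positive probability. We require three properties.

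\begin{enumerate}[({W}1)]
\item The distribution $\mu$ of $U_T$ does not depend on $G$.
\item Let $v$ be an assignment on $\cW(G)$ with $\|v\|\leq2^m$. For every $i$, conditioned on any values of the seeds drawn up to $U_i$,
\[
\E\sum_{j=i}^{T-1}\max\big\{0,\ \wt(v_{U_j})-\wt(v_{U_{j+1}})\big\}\leq\eta\|v\|,\qquad\text{where }\eta:=4W^{-4}.
\]
\item The system $\cW(G)$ has size $W^{O(t^2)}$ and can be listed in time $W^{O(t^2)}$.
\end{enumerate}

\begin{lemma}\label{walks}
There are walks in $V$ with each of the following guarantees.
\begin{enumerate}
\item (Block walk.) The last view has width at most $\ell$, and all views have width at most $\max\{\dim G,\ell\}+\lceil W/(8t)\rceil$.
\item (Matrix walk.) With $k:=\lceil\sqrt W\rceil$, the last view has width at most $\ell k$, and all views have width at most $\dim G+(\ell+1)k$.
\end{enumerate}
\end{lemma}

\begin{proof}
A step to a larger view contributes nothing to the sum in (W2), since the earlier table is a marginal of the later one. Every other step will go from $Z+[Y]$ to $Z+[A_sY]$, where $Z$ and $Y$ are determined by the past and $s$ is fresh. By Lemma \ref{condense}, such a step contributes at most $2W^{-6}\|v\|$ in expectation for each column of $Y$.

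\medskip\noindent\emph{The block walk.} Put $b:=8t$ and write $V=V_1\oplus\dots\oplus V_b$ with $\dim V_i\leq\lceil W/b\rceil$. Let $B_i$ be a fixed basis of $V_i$ and let $F_0$ be a basis of $G$. We regard all of these as columns of length $W$, padded with zeros. For $i=1,\dots,b$, do the following.
\begin{enumerate}[(i)]
\item Delete the $V_i$-component of every entry of $F_{i-1}$, and stack the result on top of $B_i$ to get a column $Y_i$. Move up from $[F_{i-1}]$ to $[Y_i]=[F_{i-1}]+V_i$.
\item Draw a seed $s_i$, and let $F_i$ be $A_{s_i}Y_i$, padded to length $W$. Move down to $[F_i]$.
\end{enumerate}
We claim that the components of $F_i$ in $V_1,\dots,V_i$ depend only on $s_1,\dots,s_i$. The $V_i$-component of $Y_i$ consists of zeros stacked on $B_i$. For $j<i$, its $V_j$-component consists of that of $F_{i-1}$ stacked on zeros. The claim follows by induction, and the case $i=b$ gives (W1). There are $b$ downward steps with one column each, which gives (W2). There are $q^b$ choices of seeds, which gives (W3). The width bounds follow from $\dim[F_i]\leq\ell$ for $i\geq1$.

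\medskip\noindent\emph{The matrix walk.} Arrange a basis of $V$, padded with zeros, in a $k\times k$ matrix $X$. Let $x_j$ be its $j$-th column, so that $V=[x_1]\oplus\dots\oplus[x_k]$. Let $X_j$ be $X$ with all columns after the $j$-th set to zero. Let $G_j$ be the projection of $G$ to $[x_{j+1}]\oplus\dots\oplus[x_k]$. Then
\[
G_0=G,\qquad G_k=0,\qquad G_{j-1}+[x_j]=G_j+[x_j].
\]
Below, $A$, $B$ and $A'$ denote matrices from Lemma \ref{condense}, cut down to their first $k$ columns. For $j=1,\dots,k$, round $j$ starts at $G_{j-1}+[AX_{j-1}]$. For $j=1$ this view is $G$, whatever $A$ is. The round makes five moves:
\[
\begin{array}{ll}
\text{up to} & G_j+[x_j]+[AX_{j-1}],\\[2pt]
\text{down, with a fresh $B$, to} & G_j+[x_j]+[AX_{j-1}B^{\mathsf T}],\\[2pt]
\text{up to} & G_j+[x_j]+[X_{j-1}B^{\mathsf T}],\\[2pt]
\text{down, with a fresh $A'$, to} & G_j+[A'x_j]+[A'X_{j-1}B^{\mathsf T}],\\[2pt]
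\text{up to} & G_j+[A'X_j].
\end{array}
\]
The next round uses $A'$ in place of $A$. The walk ends at $[A'X]$ for a uniformly random $A'$, which gives (W1). The first downward move hashes the $\ell$ columns of $(AX_{j-1})^{\mathsf T}$, and the second hashes the $\ell+1$ columns of $(x_j\mid X_{j-1}B^{\mathsf T})$. The expectation in (W2) is therefore at most $4k(\ell+1)W^{-6}\|v\|\leq\eta\|v\|$. Each link is determined by its position in the walk and by at most two seeds. Hence there are at most $5kq^2$ links, which gives (W3). The width bounds can be read from the list of moves.
\end{proof}

\section{Gluing Sparse Tables on Narrow Views}

We keep the parameters of Section \ref{seclemmas}. This section proves our local-to-global theorem.

\begin{theorem}\label{gluingthm}
Let $\dim V=n$ and let $G_1,\dots,G_r$ be $r\geq1$ views of width at most $\ell+3$. In time polynomial in $r$ and $2^m$, one can construct a system in $V$ such that:
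\begin{enumerate}
\item It contains $G_1,\dots,G_r$, has size at most $r\cdot2^{m/t}$, and has width at most $(1+4/t)m$.
\item Every assignment $v$ with $\|v\|\leq2^{(1-1/t)m}$ is induced by a table $\nu$ on $V$ with $\wt(\nu)\leq2^m$.
\end{enumerate}
\end{theorem}

Say that a system in $V$ is \emph{$\beta$-sound} if every assignment $v$ with $\beta\|v\|\leq2^m$ is induced by a table $\nu$ on $V$ with $\wt(\nu)\leq\beta\|v\|$. We first turn each of our walks into a sound system.

\begin{lemma}\label{gadget}
Let $W$ be admissible, let $\dim V\leq W$, and let $G_1,\dots,G_r$ be $r\geq1$ views of width at most $\ell+3$. In time $r\cdot W^{O(t^2)}$, one can construct a $2$-sound system in $V$ of size $r\cdot W^{O(t^2)}$ that contains these views. Its width can be made at most $\ell+4+W/(4t)$, or at most $8\ell\sqrt W$, as we choose.
\end{lemma}

\begin{proof}
We may assume that $V\neq0$. Take one of the walks from Lemma \ref{walks}. The views in the support of $\mu$ will be called \emph{endpoints}. The views and links of the systems $\cW(E)$, where $E$ ranges over the endpoints, will be called \emph{core} views and links.

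Fix a basis $\xi_1,\dots,\xi_d$ of $V$. For a form $\varphi=\sum_ia_i\xi_i$, write $\varphi_j:=\sum_{i\leq j}a_i\xi_i$. Fix also a basis of each core view $U$. The \emph{tests} of $U$ are the spaces
\[
[\xi_j],\qquad[\varphi_j],\qquad[\varphi_{j-1},\xi_j],
\]
where $1\leq j\leq d$ and $\varphi$ ranges over the basis of $U$. There are at most $3W^2$ of them. Our system consists of:
\begin{enumerate}[(i)]
\item the systems $\cW(G)$, where $G$ is one of $G_1,\dots,G_r$, or an endpoint, or a view $U+\tau$ with $U$ a core view and $\tau$ a test of $U$;
\item for each core view $U$, a link for every inclusion among $U$ and the views $U+\tau$;
\item for each core link $U\subseteq U'$ and each $j$, the link $U+[\xi_j]\subseteq U'+[\xi_j]$.
\end{enumerate}
The bounds on size and time follow from (W3). With the block walk, the width is at most $\ell+2\lceil W/(8t)\rceil+2\leq\ell+4+W/(4t)$. With the matrix walk, it is at most $(3\ell+2)k+2\leq8\ell\sqrt W$. We prove soundness in four steps.

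\medskip\noindent\emph{Step 1: endpoints have nearly maximal support.} Let $u$ be any assignment with $\|u\|\leq2^m$. Every view of the system occurs in one of the walks in (i). Condition such a walk on seeds that lead to a view where $\|u\|$ is attained. By (W2), some continuation reaches an endpoint $E_0$ with
\begin{equation}\label{someendpoint}
\wt(u_{E_0})\geq(1-\eta)\|u\| .
\end{equation}
Applying (W1) and (W2) to the walk that starts at $E_0$, we get
\begin{equation}\label{typicalendpoint}
\E_{E\sim\mu}\wt(u_E)\geq(1-2\eta)\|u\| .
\end{equation}

From now on, fix an assignment $v$ with $K:=\|v\|$ satisfying $0<2K\leq2^m$. Put $\Delta:=11\eta K$, and call a core view $U$ \emph{full} if $\wt(v_U)\geq K-\Delta$.

Suppose that $U$ is full and that $v_U$ is a marginal of $v_{U^+}$ for some view $U^+\supseteq U$ of the system. Call $p\in\supp v_U$ \emph{simple in $U^+$} if exactly one point of $\supp v_{U^+}$ lies above it. That point then has table entry $v_U(p)$. Every $p\in\supp v_U$ has at least one point of $\supp v_{U^+}$ above it, and $\wt(v_{U^+})\leq K$. Therefore
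\begin{equation}\label{simple}
\text{all but at most $\Delta$ points of $\supp v_U$ are simple in $U^+$.}
\end{equation}

\medskip\noindent\emph{Step 2: a full view determines a table on $V$.} Let $U$ be full. Call $p\in\supp v_U$ \emph{good} if it is simple in $U+\tau$ for every test $\tau$. By (\ref{simple}), at most $3W^2\Delta$ points are not good. For a good $p$, let $p_\tau$ be the unique point of $\supp v_{U+\tau}$ above $p$. By the links in (ii), $p_\tau$ lies above $p_{\tau'}$ whenever $\tau'\subseteq\tau$.

Define a point $\hat p$ of $V$ by $\hat p(\xi_j):=p_{[\xi_j]}(\xi_j)$. We claim that $\hat p$ lies above $p$. Let $\varphi=\sum_ia_i\xi_i$ be in the basis of $U$. The map $p_{[\varphi_{j-1},\xi_j]}$ is linear, so
\[
p_{[\varphi_j]}(\varphi_j)=p_{[\varphi_{j-1}]}(\varphi_{j-1})+a_j\,\hat p(\xi_j),
\]
where the first term on the right is $0$ for $j=1$. By induction, $p_{[\varphi_j]}(\varphi_j)=\hat p(\varphi_j)$ for all $j$. For $j=d$ we have $\varphi_d=\varphi\in U$, and this identity reads $p(\varphi)=\hat p(\varphi)$. The claim follows. Hence the table $\nu_U$ on $V$ that has entry $v_U(p)$ at $\hat p$ for each good $p$, and is zero elsewhere, satisfies
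\begin{equation}\label{explains}
\wt(\nu_U)\leq K\qquad\text{and}\qquad\wt\big(v_U-\nu_U|_U\big)\leq3W^2\Delta .
\end{equation}

\medskip\noindent\emph{Step 3: linked full views determine nearly the same table.} Let $U\subseteq U'$ be a core link between full views. Call $p\in\supp v_U$ \emph{matched} if it is good, it is simple in $U'$ and in every $U'+[\xi_j]$, and the point $p'\in\supp v_{U'}$ above it is good. By (\ref{simple}), the number of unmatched points is at most
\[
(3W^2+1+W+3W^2)\Delta\leq8W^2\Delta .
\]
Consequently, all but at most $9W^2\Delta$ points of $\supp v_{U'}$ are of the form $p'$ for a matched $p$.

Let $p$ be matched and fix $j$. Let $p''$ be the only point above $p$ in the support of $v_{U'+[\xi_j]}$. Taking the marginal on $U'$ shows that $p''$ lies above $p'$, so $p''=p'_{[\xi_j]}$. Taking the marginal along the link in (iii) shows that $p''$ lies above $p_{[\xi_j]}$. Thus $\hat p$ and $\widehat{p'}$ agree on $\xi_j$. Since $j$ was arbitrary, $\hat p=\widehat{p'}$. We also have $v_U(p)=v_{U'}(p')$, and so
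\begin{equation}\label{neighbors}
\wt(\nu_U-\nu_{U'})\leq17W^2\Delta .
\end{equation}

\medskip\noindent\emph{Step 4: halving the support.} Let $E_0$ be an endpoint that satisfies (\ref{someendpoint}) for $v$. It is a full view. Let $u$ be the difference between $v$ and the assignment induced by $\nu_{E_0}$. Then $u$ is an assignment and $\|u\|\leq2K\leq2^m$.

Run the walk from $E_0$, and let $E\sim\mu$ be its last view. By (W2) for $v$ and Markov's inequality, with probability at least $\frac9{10}$ the support sizes of $v$ drop by at most $10\eta K$ in total. In that event, every view on the walk is full. Applying (\ref{neighbors}) to each of the at most $5W$ steps, and (\ref{explains}) to $E$, we get
\[
\wt(u_E)\leq\wt\big(v_E-\nu_E|_E\big)+\wt(\nu_E-\nu_{E_0})\leq100W^3\Delta=\frac{4400K}{W}\leq\frac K5 .
\]
Outside that event, $\wt(u_E)\leq2K$. Hence $\E_{E\sim\mu}\wt(u_E)\leq\frac25K$, and (\ref{typicalendpoint}) applied to $u$ gives $\|u\|\leq\frac12K$.

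We now repeat the argument with $u$ in place of $v$, until the zero assignment is reached. The subtracted tables add up to a table on $V$ that induces $v$, and its support has size at most $K+\frac K2+\frac K4+\dots\leq2K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gluingthm}]
We begin with the system that has views $V,G_1,\dots,G_r$ and links $G_i\subseteq V$. It is trivially $2$-sound, its size is at most $3r$, and its width is at most $W_0:=n+\ell+3$. We then reduce the width in rounds.

\medskip\noindent\emph{One round.} Let $\cS$ be a $\beta$-sound system containing $G_1,\dots,G_r$, where $\beta\geq2$. Suppose that its width is at most an admissible $W$. For every view $U$ of $\cS$, fix a basis $Y_U$, written as a column, and put $U^{(s)}:=[A_sY_U]\subseteq U$. Here the matrices $A_s$ come from Lemma \ref{condense}. Apply Lemma \ref{gadget} inside each $U$, with the following prescribed views:
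\begin{itemize}
\item $U^{(s)}$, for every seed $s$;
\item $U'^{(s)}$, for every link $U'\subseteq U$ of $\cS$ and every seed $s$;
\item $U$ itself, if it is one of $G_1,\dots,G_r$.
\end{itemize}
Let $\cS'$ be the union of the resulting systems. It contains $G_1,\dots,G_r$. Each view or link of $\cS$ accounts for at most $q+1$ prescribed views, so the size grows by a factor of at most $W^{O(t^2)}$.

We claim that $\cS'$ is $2\beta$-sound. Let $v$ be an assignment on $\cS'$ with $K:=\|v\|$ and $2\beta K\leq2^m$. For each view $U$ of $\cS$, Lemma \ref{gadget} gives a table $w_U$ on $U$, with $\wt(w_U)\leq2K$, that induces $v$ on the system built inside $U$. Consider a link $U'\subseteq U$ of $\cS$. The table $w_U|_{U'}-w_{U'}$ has support of size at most $4K\leq2^m$. Its marginal on each $U'^{(s)}$ vanishes, because that view was prescribed in both $U$ and $U'$. By Lemma \ref{condense}, the table is zero.

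So $w$ is an assignment on $\cS$ with $\|w\|\leq2K$. By the soundness of $\cS$, it is induced by a table $\nu$ on $V$ with $\wt(\nu)\leq2\beta K$. This table also induces $v$, which proves the claim.

\medskip\noindent\emph{The schedule.} While $W>(8\ell)^4$, we use the matrix walk, which replaces $W$ by $\lfloor8\ell\sqrt W\rfloor\leq W^{3/4}$. This takes $O(\log\log W_0)=O(\log m)$ rounds, and the product of the values of $W$ over these rounds is at most $W_0^4$.

After that, while $W>(1+1/t)\ell$, we use the block walk, which replaces $W$ by $W':=\lfloor\ell+4+W/(4t)\rfloor$. Since $W-\ell>\ell/t\geq16$, we have
\[
W'-\ell\leq4+\frac{\ell}{4t}+\frac{W-\ell}{4t}\leq\frac34(W-\ell).
\]
This takes $O(\log m)$ rounds, each with $W\leq(8\ell)^4$. All values of $W$ that occur are admissible.

The final width is at most $(1+1/t)\ell\leq(1+4/t)m$. The final size is at most
\[
3r\cdot W_0^{O(t^2)}\cdot2^{O(t^2\log^2m)}\leq r\cdot2^{m/t},
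\]
because $m\geq c_0\log n$ and $c_0$ is large. The final system is $\beta$-sound for some $\beta=2^{O(\log m)}\leq2^{m/t}$, which gives the second property. Each round takes time polynomial in $r$ and $2^m$.
\end{proof}

\section{Decoding Fixed Codes and Lattices from Few Errors}

We now derive the theorems of the introduction from Theorem \ref{gluingthm}.

\begin{proof}[Proof of Theorem \ref{syndromethm}]
Put $t:=\lceil8/\gamma\rceil$ and $m:=\lfloor(\log N)/(1+6/t)\rfloor$. If $c$ is large enough, then $m\geq c_0\log n$. Let $V$ have one basis form for each wire of $f$, so that a point of $V$ gives a bit to every wire. Let $x_z$ be the point that records the computation of $f$ on $z$.

Let $Y$ be the column of all wire forms, and let $Y_{\mathrm{out}}$ be the column of output forms. For a wire $g$, let $Z_g$ be the span of the forms of $g$ and of the at most two wires that feed it. With the matrices of Lemma \ref{condense} for $W=n+\ell+3$, define the views
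\[
G_{g,s}:=Z_g+[A_sY]\qquad\text{and}\qquad O_s:=[A_sY_{\mathrm{out}}].
\]
They have width at most $\ell+3$, and there are at most $(n+1)q\leq2^{m/t}$ of them. Let $\cS$ be the system that Theorem \ref{gluingthm} builds from these views. It has at most $2^{2m/t}\leq N^\gamma$ views.

We introduce a coordinate $v_U(p)$ for each view $U$ of $\cS$ and each point $p$ of $U$. There are at most $2^{(1+6/t)m}\leq N$ such coordinates, and we add dummy coordinates to reach exactly $N$. The rows of $H$ are the following linear expressions:
\begin{enumerate}[(i)]
\item $v_U|_{U'}(p)-v_{U'}(p)$, for each link $U'\subseteq U$ and each point $p$ of $U'$;
\item $v_{G_{g,s}}(p)$, for each gate $g$, each seed $s$ and each point $p$ whose restriction to $Z_g$ violates the gate;
\item each dummy coordinate;
\item $v_{O_s}(p)$, for each seed $s$ and each point $p$ of $O_s$.
\end{enumerate}
Let $e_z$ have a $1$ at the point $x_z|_U$ of each view $U$, and zeros elsewhere. Its weight is at most $N^\gamma$, and $z$ can be read from its entries on the views $G_{g,s}$. Rows (i)--(iii) vanish on $e_z$. Row (iv) equals $1$ if $p$ assigns the vector $A_sf(z)$ to $A_sY_{\mathrm{out}}$, and equals $0$ otherwise. Replacing $f(z)$ by $y$ in this description defines $\sigma_y$, and proves the first property.

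For the second property, let $f$ be injective, let $P$ be a prime, and take $\Gamma=\Z/P\Z$. Suppose that $v\in\Gamma^N$ satisfies $Hv=0$ and $\wt(v)\leq N^{1-\gamma}$. By (iii), its dummy coordinates vanish. By (i), it is an assignment on $\cS$. Moreover,
\[
\|v\|\leq N^{1-8/t}\leq\tfrac12N^{1-7/t}\leq2^{(1-1/t)m}.
\]
So $v$ is induced by a table $\nu$ on $V$ with $\wt(\nu)\leq2^m$.

Fix a gate $g$, and let $\nu_g$ be the part of $\nu$ that is supported on points violating $g$. Each entry of $\nu_g|_{[A_sY]}$ is a sum of expressions from (ii), and hence is zero. Lemma \ref{condense} gives $\nu_g=0$. As this holds for every gate, $\nu$ is supported on points of the form $x_z$.

By (iv), the table $\nu|_{[Y_{\mathrm{out}}]}$ has zero marginal on every $O_s$, so it is zero by Lemma \ref{condense}. Since $f$ is injective, distinct points $x_z$ have distinct restrictions to $[Y_{\mathrm{out}}]$. Therefore $\nu=0$, and so $v=0$.
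\end{proof}

The next lemma raises the minimum distance from $N^{1-\gamma}$ to linear, using the expander construction of \cite{ABNNR92}.

\begin{lemma}\label{amplify}
For all $\delta\in(0,\frac12)$ and $\varepsilon\in(0,1)$ there is an integer $c$ as follows. Given an injective circuit $f$ of size $n\geq2$ and an integer $N\geq n^c$, one can construct in time $N^{O(1)}$ a linear code $C_f\subseteq\F_2^N$ with $d_{\min}(C_f)\geq\delta N$, and a circuit $y\mapsto w_y\in\F_2^N$. If $y=f(z)$, then $w_y$ is within distance $N^\varepsilon<\delta N/2$ of a codeword of $C_f$, and $z$ can be computed from $w_y$ and that codeword in time $N^{O(1)}$.
\end{lemma}

\begin{proof}
Put $\gamma:=\varepsilon/(2\kappa+3)$ and $M:=\lfloor N^{1-(\kappa+1)\gamma}\rfloor$. Apply Theorem \ref{syndromethm} with length $M$, and let $C_0\subseteq\F_2^M$ be the kernel of $H$ modulo $2$. Take the graph of Lemma \ref{expanders} with $\lambda=M^{-\gamma}$, whose degree is $D=O(N^{\kappa\gamma})$. Fix $\delta'\in(\delta,\frac12)$. Lemma \ref{goodcodes} provides a linear code of dimension $D$, length $O(D)$ and relative distance at least $\delta'$.

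Define an injective linear map $\Psi:\F_2^M\to\F_2^N$ as follows. At each vertex, collect the $D$ input bits at its neighbors and encode them with this code. The $M$ resulting blocks have total length $O(DM)=o(N)$. Repeat this string as many times as fits into $N$ coordinates, and pad with zeros. Set $C_f:=\Psi(C_0)$.

A nonzero word of $C_0$ has density at least $M^{-\gamma}$. By Lemma \ref{expanders}, at least a $1-M^{-\gamma}$ fraction of its blocks are nonzero. Hence $d_{\min}(C_f)\geq(\delta'-o(1))N\geq\delta N$.

Given $y$, solve $Hw=\sigma_y$ over $\F_2$, taking $w=0$ if there is no solution, and set $w_y:=\Psi(w)$. If $y=f(z)$, then $w-e_z\in C_0$, so $w_y-\Psi(e_z)\in C_f$. Each input bit of $\Psi$ affects at most $DN/M$ output bits. Thus
\[
\wt(\Psi(e_z))\leq M^\gamma\cdot\frac{DN}{M}=O\big(N^{(2\kappa+2)\gamma}\big)\leq N^\varepsilon .
\]
From the codeword we obtain $\Psi(e_z)$, then $e_z$ by linear algebra, and then $z$.
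\end{proof}

We also use the standard injective circuits of a language $\mathcal L\in\UP$. Pad its witnesses so that all witnesses for inputs of length $k$ have a common length. For $x\in\{0,1\}^k$, define
\begin{equation}\label{upcircuit}
f_k(x,w):=\begin{cases}(0,x,0^{|w|})&\text{if $w$ is a witness for $x$,}\\(1,x,w)&\text{otherwise.}\end{cases}
\end{equation}
This map is injective because witnesses are unique. To decide whether $x\in\mathcal L$, apply a left inverse of $f_k$ to $(0,x,0^{|w|})$ and check whether the result contains a witness for $x$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
The implications $2\Rightarrow3$ and $4\Rightarrow5$ are immediate.

\medskip\noindent$1\Rightarrow2$. Let $C\subseteq\F_2^N$ have minimum distance $d$ and an $N\times N$ parity-check matrix $H$. Consider the circuit that maps $e\in\F_2^N$ to $(0,He)$ if $\wt(e)<d/2$, and to $(1,e)$ otherwise. It is injective and has size $N^{O(1)}$. We use its left inverse as the advice. On input $(0,Hw)$, the inverse returns the error in the received word $w$.

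\medskip\noindent$1\Rightarrow4$. Let $L\subseteq\Z^N$ be a lattice, put $S:=\lceil\sqrt N/(1-2\alpha)\rceil+1$, and let $L':=S\cdot L$. Suppose that the target $w$ is within $\alpha\lambda_1(L)$ of $u\in L$, and let $w'$ be a nearest integer vector to $Sw$. Since $\lambda_1(L)\geq1$, we have
\[
\|w'-Su\|_2\leq\alpha\lambda_1(L')+\tfrac12\sqrt N<\tfrac12\lambda_1(L').
\]
Consider a circuit whose input is an integer vector $e$, with enough bits per coordinate to represent all integers of absolute value at most $\lambda_1(L')$. It outputs $(0,e\bmod L')$ if $4\|e\|_2^2<\lambda_1(L')^2$, and $(1,e)$ otherwise, padded to a common length. Here $e\bmod L'$ is the representative of $e$ in the fundamental parallelepiped of the basis, and the integer $\lambda_1(L')^2$ is hardwired. The circuit is injective, and its size is polynomial in the description length of $L$. Its left inverse maps $(0,w'\bmod L')$ to $w'-Su$, which reveals $u$.

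\medskip\noindent$3\Rightarrow1$. Given an injective circuit $f$ of size $n$, take the code $C_f$ from Lemma \ref{amplify} with $N=n^{O(1)}$. Let $C$ be maximal among the linear codes that contain $C_f$ and have minimum distance at least $\delta N$. By maximality, every word of $\F_2^N$ is at distance less than $\delta N$ from $C$. Hence $|C|\cdot2^{h(\delta)N}\geq2^N$, so $C$ has rate at least $1-h(\delta)$. On input $w_{f(z)}$, a decoder for $C$ must return the nearby codeword of $C_f$, from which we recover $z$. Hardwiring the advice gives a left inverse of size $n^{O(1)}$.

\medskip\noindent$5\Rightarrow1$. Given an injective circuit $f$ of size $n$, apply Theorem \ref{syndromethm} with $\gamma=\varepsilon$ and $N=n^{O(1)}$ large enough that $N^{-1/2+\varepsilon}<\frac12$. Choose a prime $P\in[N,2N]$ and let
\[
L:=\{v\in\Z^N:Hv\equiv0\pmod P\}.
\]
This lattice has full rank and has a basis with entries at most $P$. A nonzero vector of $L$ either is divisible by $P$, or has more than $N^{1-\varepsilon}$ nonzero coordinates. So $\lambda_1(L)\geq N^{(1-\varepsilon)/2}$.

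Given $y=f(z)$, use Gaussian elimination to find $w\in\{0,\dots,P-1\}^N$ with $Hw\equiv\sigma_y\pmod P$. Then $w-e_z\in L$, and
\[
\|e_z\|_2\leq N^{\varepsilon/2}\leq N^{-1/2+\varepsilon}\lambda_1(L).
\]
On the target $w$, the decoder therefore returns $w-e_z$, from which we recover $z$. The lattice does not depend on $y$, so we can again hardwire the advice.

\medskip
Finally, statement 1 applied to the circuits (\ref{upcircuit}) gives $\UP\subseteq\Ppoly$. Each bit of the sorted prime factorization of an integer is a $\UP$ predicate, with the factorization itself as the witness. This gives the claim about factoring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniformthm}]
$1\Rightarrow2$. Consider the pairs $(w,i)$ for which there is a vector $v$ with $\wt(v)\leq e(N)$, $w-v\in C_N$ and $v_i=1$. The witness $v$ is unique, so these pairs form a language in $\UP$. If $\Pt=\UP$, we can compute the error one bit at a time.

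\medskip\noindent$2\Rightarrow3$. Take $e(N)=\lfloor N^{\varepsilon'}\rfloor$ for a rational $\varepsilon'\in[\varepsilon,1)$ and all large $N$.

\medskip\noindent$3\Rightarrow1$. Let $\mathcal L\in\UP$. The circuits $f_k$ of (\ref{upcircuit}) can be built in polynomial time, and we may pad them so that their size $n(k)$ is a strictly increasing polynomial. Let $c$ be the constant of Lemma \ref{amplify} for $\delta=\frac14$ and $\varepsilon$, and put $\rho:=(1-R')/2$ for a rational $R'\in[R,1)$.

For each large $N$, let $k$ be the largest integer with $n(k)^c\leq\lfloor\rho N\rfloor$. Define $C_N$ as the direct sum of two codes. The first is the code $C_{f_k}$ of length $\lfloor\rho N\rfloor$. The second is a code from Lemma \ref{goodcodes} of rate at least $1-\rho$, on the remaining coordinates. This family is explicit and asymptotically good, and its rate is at least $(1-\rho)^2\geq R$.

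Given $x\in\{0,1\}^k$, choose $N=k^{O(1)}$ with $\lfloor\rho N\rfloor=n(k)^c$, and put $y:=(0,x,0\cdots0)$. Run the decoder for $C_N$, within its polynomial time bound, on the word $w_y$ padded with zeros. If $x\in\mathcal L$, then Lemma \ref{amplify} recovers the witness from the output. We accept exactly when a valid witness is found. Hence $\mathcal L\in\Pt$.
\end{proof}

We end with a consequence for tensor codes. Abbe, Sandon and Sprumont \cite{ASS26} showed that for any linear code $C$, the power $C^{\otimes k}$ can be decoded in polynomial time from $\lceil d_{\min}(C)^{k-1}/2\rceil-1$ errors. For asymptotically good codes of length $N$ and fixed $k$, this is $\Omega(N^{k-1})$ errors. That exponent cannot be improved in general.

\begin{corollary}
Suppose that $\Pt\neq\UP$ and let $\varepsilon\in(0,1)$. There is an explicit asymptotically good family $C_N$ such that for every fixed $k\geq1$, no polynomial-time algorithm decodes $C_N^{\otimes k}$ from $N^{k-1+\varepsilon}$ errors.
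\end{corollary}

\begin{proof}
By Theorem \ref{uniformthm}, some explicit asymptotically good family cannot be decoded from $N^\varepsilon$ errors in polynomial time. Compute a nonzero codeword $u_0\in C_N$. If $w$ is within distance $N^\varepsilon$ of $u\in C_N$, then $w\otimes u_0^{\otimes(k-1)}$ is within distance $N^{k-1+\varepsilon}$ of $u\otimes u_0^{\otimes(k-1)}$. For large $N$ this is less than half the minimum distance of $C_N^{\otimes k}$, so a decoder for that code would reveal $u$.
\end{proof}

\end{document}
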